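\documentclass[envcountsame]{llncs}

\usepackage{amsmath,amssymb}

\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\lp}{\mathrm{loop}}
\newcommand{\wit}{\mathrm{wit}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Ops}{\mathcal{O}}
\newcommand{\Rect}{\mathcal{R}}
\newcommand{\pad}[1]{#1^{\sharp}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}
\pagestyle{plain}

\title{Craig and Lyndon Interpolation for Propositional Dynamic Logic
with Intersection and Converse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
  We prove that propositional dynamic logic with intersection and converse
  (ICPDL) has Craig interpolation, in Lyndon's stronger form, for propositional
  letters and atomic programs alike. The same holds for PDL with intersection
  alone, for PDL with loops, for CPDL$^+$ and its treewidth levels, and for unary
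  negation logic with transitive closure. Craig interpolation was previously
  known for PDL and for PDL with converse. Our method applies a tableau rule for
  unfulfillable eventualities to pairs of states, and records a separating
  formula whenever the rule closes a pair. The interpolants have elementary size.
\end{abstract}

\section{Introduction}

Propositional dynamic logic (PDL) describes labelled graphs using modalities
indexed by regular expressions with tests. Adding the converse of programs gives
CPDL, adding their intersection gives IPDL, and adding both gives ICPDL.
Intersection can demand or forbid cycles, so IPDL and ICPDL have neither the tree
model property nor the finite model property. They are nevertheless
decidable~\cite{danecki,gll}. So are the larger logics CPDL$^+$ and UNTC, in which
any conjunctive query over programs is again a program~\cite{ffp,ff}. A logic has
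\emph{Craig interpolation} if every valid implication $\varphi\to\psi$ factors
through a formula of that logic whose symbols are common to $\varphi$ and~$\psi$.

Interpolation for PDL was open for decades. Borzechowski et al.~\cite{pdl} proved
it using cyclic tableaux, and Kloibhofer, Trucco Dalmas and Venema~\cite{cpdl}
extended the result to CPDL using a cyclic calculus with analytic cut. Both proofs
follow an eventuality along a path, whereas an eventuality with intersection is
fulfilled by a graph with cycles. Interpolation is also known for the one-way and
two-way $\mu$-calculi~\cite{dh,kv} and for unary negation logic with and without
fixpoints~\cite{bcv-fix,cs}, but these results do not provide interpolants in a
dynamic logic. As far as we know, the question has remained open for all the
extensions of PDL by loops or intersection.

We answer it positively for IPDL, ICPDL, CPDL$^+$, UNTC and the other logics in
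Table~\ref{tab:logics}. Our interpolants also respect the polarity of every
symbol, as in Lyndon's theorem. Our construction resembles the tableau method of
Gor\'e and Widmann for CPDL~\cite{gw}. That method caches states globally, checks
each state for compatibility with its parent, and closes a node once one of its
eventualities cannot be fulfilled through nodes that are still open. We apply a similar
closing rule to \emph{pairs} of states, one for $\varphi$ and one for $\neg\psi$.
When a pair is closed, the possible ways of fulfilling the offending eventuality
can be described by a formula, and this formula separates the two states.

Several other ingredients have precedents. Elimination procedures for PDL go back
to Pratt~\cite{pratt}, and Benedikt, ten Cate and Vanden Boom extract interpolants
for guarded logics from an elimination of mosaics~\cite{bcv-eff}. The insight that
the equations arising from one eventuality can be solved inside PDL is central
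to~\cite{pdl}. Our states resemble the expansions that Hubi\v{c}ka and
Ne\v{s}et\v{r}il use to amalgamate structures with forbidden
homomorphisms~\cite{hn}, and Lemma~\ref{lem:split} is a Kleene theorem in the style
of Lodaya and Weil~\cite{lw}. None of these results is assumed. The appendix
contains a self-contained proof of the main theorem.

\section{Syntactic Preliminaries}

Structures are relational, non-empty and possibly infinite. Unary symbols are
called \emph{letters} and binary symbols \emph{atomic programs}. Symbols of higher
arity occur only in the last logic of Table~\ref{tab:logics}. A \emph{fact} is a
symbol together with a tuple in its interpretation.

\begin{definition}
  A \emph{graph} is a structure with two \emph{terminals}, its source and its
  target. It is \emph{pointed} if they coincide. An \emph{operation} is a finite
  graph~$O$ with a list of $m\geq0$ pairs of elements, its \emph{slots}, such that
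  every non-terminal element lies on a slot. It is \emph{pure} if it has no facts,
  and \emph{connected} if its slots, read as undirected edges, connect all its
  elements.

  For binary relations $X_1,\dots,X_m$ on a structure~$M$, the relation
  $O(X_1,\dots,X_m)$ consists of the images of the pair of terminals under those
  homomorphisms $O\to M$ which map the $j$-th slot into $X_j$ for every~$j$.
\end{definition}

Composition~$;$, intersection~$\cap$, converse~$^-$ and
$\lp(X):=\{(x,x)\mid(x,x)\in X\}$ are pure connected operations. The universal
relation~$U$ is the pure operation with two distinct terminals and no slots.

\begin{definition}
  Let $\Ops$ be a set of operations containing composition. The formulae and
  programs of $\mathrm{PDL}[\Ops]$ are as follows, where $p$ is a letter, $a$ is an
  atomic program and $O\in\Ops$:
  \begin{align*}
    \varphi&::=p\mid\top\mid\bot\mid\neg\varphi\mid\varphi\wedge\varphi
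             \mid\varphi\vee\varphi\mid\dia{\pi}\\
    \pi&::=a\mid\varphi?\mid\pi\cup\pi\mid\pi^*\mid O(\pi,\dots,\pi)\enspace.
  \end{align*}
\end{definition}

Programs denote binary relations as usual, and $\dia{\pi}$ holds at the elements
with a $\pi$-successor. We write $\dia{\pi}\varphi$ for $\dia{\pi;\varphi?}$ and
$[\pi]\varphi$ for $\neg\dia{\pi}\neg\varphi$. A formula is \emph{valid} if it holds
at all elements of all structures. Table~\ref{tab:logics} lists the logics we
treat. There, the \emph{width} of an operation is the treewidth of the undirected
graph formed by its slots and one further edge between its terminals.
Section~\ref{sec:cons} relates the last line to the usual first-order syntax of
UNTC.

\begin{table}[t]
  \caption{The logics covered by Theorem~\ref{thm:main}}
  \label{tab:logics}
  \centering
  \begin{tabular}{|l|l|l|}
    \hline
    Kind & Logic & Operations besides composition\\ \hline
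    forward & PDL & none\\
            & loop-PDL & $\lp$\\
            & IPDL & $\cap$\\ \hline
    connected & CPDL & $^-$\\
            & loop-CPDL & $^-$, $\lp$\\
            & ICPDL & $^-$, $\cap$\\
            & CPDL$^+_k$, $k\geq2$ & pure connected operations of width $\leq k$\\
            & CPDL$^+$ & all pure connected operations\\ \hline
    global & $\mathrm{PDL}[\Ops]$ & any set of pure operations containing $U$\\
           & UNTC & all operations\\ \hline
  \end{tabular}
\end{table}

\begin{definition}
  An occurrence of a symbol or subformula is \emph{positive} if it lies under an
  even number of negations, and \emph{negative} otherwise. This includes
  occurrences inside tests and operations. Let $\sig^+(\varphi)$ and
  $\sig^-(\varphi)$ be the sets of symbols with a positive, respectively negative,
  occurrence in~$\varphi$. A \emph{Lyndon interpolant} for $\varphi\to\psi$ is a
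  formula~$\theta$ such that $\varphi\to\theta$ and $\theta\to\psi$ are valid and
  \[ \sig^+(\theta)\subseteq\sig^+(\varphi)\cap\sig^+(\psi)\enspace,\qquad
     \sig^-(\theta)\subseteq\sig^-(\varphi)\cap\sig^-(\psi)\enspace. \]
\end{definition}

To \emph{plug} a graph~$G$ into a pair $(u,v)$ of elements of a structure, we add a
disjoint copy of~$G$ and identify its source with~$u$ and its target with~$v$. To
\emph{glue} a pointed graph at~$v$ is to plug it into $(v,v)$. The graph
$O(G_1,\dots,G_m)$ results from plugging each $G_j$ into the $j$-th slot of~$O$, and
$G\parallel C$ results from plugging $G$ into the terminals of the graph~$C$.

\begin{definition}
  A program is \emph{flat} if all its tests have the form $p?$ or $\top?$. Its set
  of \emph{witnesses} is the following set of finite graphs, taken up to
  isomorphism. The only witness of~$a$ is an $a$-edge between two distinct
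  terminals. The only witness of $p?$ is one element with the letter~$p$, and that
  of $\top?$ is one element without facts. Further,
  \begin{align*}
    \wit(\rho\cup\rho')&:=\wit(\rho)\cup\wit(\rho')\\
    \wit(O(\rho_1,\dots,\rho_m))&:=\{O(G_1,\dots,G_m)\mid G_j\in\wit(\rho_j)\}\\
    \wit(\rho^*)&:=\wit(\top?)\cup\{G_1;\dots;G_k\mid k\geq1,\ G_j\in\wit(\rho)\}
    \enspace.
  \end{align*}
\end{definition}

By induction on a flat program~$\rho$, a pair $(x,y)$ belongs to~$\rho$ in~$M$ iff
some witness of~$\rho$ has a homomorphism to~$M$ which sends its source to~$x$ and its
target to~$y$. We use this freely. A quantity is \emph{elementary} in~$n$ if it is
bounded by a tower of exponentials in~$n$ of fixed height.

\section{An Overview of our Construction}

We put $\varphi_1:=\varphi$ and $\varphi_2:=\neg\psi$ and speak of \emph{side}~1
and \emph{side}~2. The construction tries to build a model of
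$\varphi_1\wedge\varphi_2$ by gluing finite pieces together at single elements. If
it fails, then the reasons for the failure make up an interpolant.

\paragraph{Cached States.}
Each element of the model receives one state for each side. A state records which
subformulae are true, but with intersection this is not enough: a forbidden
pattern may run through many pieces, and may enter and leave each of them many
times. So a state also records the contexts that can be glued at the element
without completing a forbidden pattern. We show that there are only finitely many
states.

\paragraph{Compatibility.}
In CPDL, compatibility concerns the two ends of one edge. Here it concerns a whole
piece. We glue a representative of its state at each element of the piece, and
require that the result tolerates every context which the state of the root
tolerates. Pieces with this property can be stacked to any depth.

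\paragraph{Closing Pairs.}
An eventuality of side~1 is fulfilled by a finite graph with a compatible
labelling by states of side~1. Such graphs can be arbitrarily large, but a single
formula says that one of them maps into a given structure. A pair of states is
closed if none of these graphs also has a compatible labelling for side~2 that
uses only open pairs. In that case the formula holds at the first state and fails
at the second, once we make it test the separators of the pairs closed earlier.
The two sides are treated symmetrically.

\paragraph{Private Programs.}
A separator must not mention an atomic program that belongs to one side only, so we
replace such programs by~$U$. If the logic lacks~$U$, we keep only the part of the
graph that the other side can reach from the root. We send the rest to an extra
element~$\infty$, at which the other side makes no demands.

\section{The Construction}

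Fix a logic~$L$ from Table~\ref{tab:logics} and formulae $\varphi_1=\varphi$ and
$\varphi_2=\neg\psi$ of~$L$, of total size~$n$. For $i\in\{1,2\}$ let
$\bar\imath:=3-i$ and
\[ \Sigma_i:=\sig^+(\varphi_i)\cap\sig^-(\varphi_{\bar\imath})\enspace. \]
A formula is \emph{$i$-admissible} if it belongs to~$L$, its positive symbols lie
in~$\Sigma_i$, and its negative symbols lie in~$\Sigma_{\bar\imath}$. Thus a Lyndon
interpolant has to be $1$-admissible, and the negation of an $i$-admissible formula
is $\bar\imath$-admissible.

\begin{definition}
  For each subformula~$\chi$ of~$\varphi_i$, including those inside tests, we take
  two fresh letters $T_\chi$ and $F_\chi$, the \emph{markers} of side~$i$. The two
  sides have different markers. We call $\chi$ \emph{positive} (\emph{negative}) if
  it has a positive (negative) occurrence in~$\varphi_i$; it may be both. We call
  $\chi$ \emph{basic} if it is a letter or has the form $\dia{\pi}$.

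  For a letter~$p$ let $p^\flat:=p?$. Let $\dia{\pi}^\flat$ be the flat program
  obtained from~$\pi$ by replacing each outermost test $\xi?$ by $T_\xi?$. The
  \emph{conflict program} of side~$i$ is
  \[ \kappa_i:=\bigcup_{\chi\text{ basic and negative}}(F_\chi?;\chi^\flat)
     \ \cup\ \bigcup_{\chi}(T_\chi?;F_\chi?)\enspace. \]
  A structure is \emph{$i$-safe} if $\kappa_i$ denotes the empty relation in it. For
  graphs $G,G'$ we write $G\preceq_iG'$ if, for every graph~$C$ such that
  $G'\parallel C$ is $i$-safe, $G\parallel C$ is $i$-safe too. We write
  $G\approx_iG'$ if $G\preceq_iG'$ and $G'\preceq_iG$.
\end{definition}

Every symbol of~$\kappa_i$ is a marker or lies in $\sig^-(\varphi_i)$. If $\chi$ is
basic and positive, then every symbol of $\chi^\flat$ is a marker or lies in
$\sig^+(\varphi_i)$.

\begin{definition}
  The \emph{padding} $\pad{M}$ of a structure~$M$ depends on the kind of~$L$. If $L$
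  is global then $\pad{M}:=M$. Otherwise $\pad{M}$ has one new element~$\infty$,
  which has a loop for every atomic program and carries every letter except the
  markers~$F_\chi$. If $L$ is forward then, in addition, every atomic program leads
  from~$\infty$ to every element of~$M$.
\end{definition}

We \emph{mark} a structure~$M$ for side~$i$ by interpreting $T_\chi$ as the set of
elements at which $\chi$ holds in~$M$, and $F_\chi$ as its complement.

\begin{definition}
  A \emph{point} of side~$i$ is a pointed graph $(\pad{M},x)$, where $M$ is marked
  for side~$i$. It is \emph{proper} if $x\in M$, and \emph{improper} if $x=\infty$.
  Two points are equivalent if both are proper or both improper, their
  distinguished elements carry the same markers, and they are related
  by~$\approx_i$. A \emph{state} is an equivalence class of points. We fix a
  representative~$R_s$ of each state~$s$.

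  The markers \emph{of}~$s$ are those of the distinguished element of~$R_s$. An
  \emph{eventuality} of a proper state~$s$ is a positive basic subformula~$\chi$
  such that $T_\chi$ is a marker of~$s$. Improper states have no eventualities.
\end{definition}

The number of states is elementary in~$n$ by Lemma~\ref{lem:index}. When we say
that a formula holds at a proper point $(\pad{M},x)$, we always evaluate it in~$M$.

\begin{definition}
  Let $H$ be a finite structure without markers, let $r\in H$, and let $\lambda$
  label the elements of~$H$ by states of side~$i$. We obtain $H[\lambda]$ by gluing
  a copy of $R_{\lambda(v)}$ at each $v\in H$. We call $\lambda$ \emph{compatible}
  with $(H,r)$ if $(H[\lambda],r)\preceq_iR_{\lambda(r)}$.

  Let $\chi$ be an eventuality of a state~$s$ of side~$i$. A \emph{candidate} for
  $(s,\chi)$ is such a triple $(H,r,\lambda)$ with the following properties:
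  \begin{enumerate}
  \item all facts of~$H$ have their symbol in $\sig^+(\varphi_i)$;
  \item all labels are proper, $\lambda(r)=s$, and $\lambda$ is compatible with
    $(H,r)$;
  \item $\dia{\chi^\flat}$ holds at~$r$ when each $v\in H$ is given the markers of
    $\lambda(v)$.
  \end{enumerate}
\end{definition}

The next proposition describes all candidates by one formula. It uses each proper
state of side~$i$ as a fresh letter, which we call a \emph{state letter}.

\begin{proposition}
  \label{prop:describe}
  For each eventuality~$\chi$ of a state~$s$ of side~$i$ there is a negation-free
  formula $D_{s,\chi}$ of~$L$, of size elementary in~$n$, whose symbols are state
  letters or lie in~$\Sigma_i$, and which has the following property. For every
  structure~$M$ and every $x\in M$, it holds at~$x$ in~$M$ iff there are a candidate
  $(H,r,\lambda)$ for $(s,\chi)$ and a map $h\colon H\to\pad{M}$ such that $h(r)=x$,
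  $h$ preserves the facts with symbols in~$\Sigma_i$, and each $h(v)$ carries the
  letter $\lambda(v)$.
\end{proposition}

A \emph{pair} $P=(s_1,s_2)$ consists of one state of each side. At any time it is
either \emph{open} or \emph{closed}. A closed pair has two \emph{separators}
$\sep_1(P)$ and $\sep_2(P)$. The current \emph{guard} of a proper state~$s$ of
side~$i$ is
\[ g_i(s):=\bigwedge\{\sep_i(P)\mid P\text{ is closed and its $i$-th component
   is }s\}\enspace. \]

\begin{definition}
  Let $P=(s_1,s_2)$ and let $\chi$ be an eventuality of~$s_i$. A \emph{piece} for
  $(P,i,\chi)$ is a candidate $(H,r,\lambda_i)$ for $(s_i,\chi)$ together with a
  labelling $\lambda_{\bar\imath}$ by states of side~$\bar\imath$, such that
  $\lambda_{\bar\imath}$ is compatible with $(H,r)$,
  $\lambda_{\bar\imath}(r)=s_{\bar\imath}$, and $(\lambda_1(v),\lambda_2(v))$ is
  open for every $v\in H$.
\end{definition}

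\begin{table}[t]
  \caption{The closing rule}
  \label{tab:rule}
  \centering
  \begin{tabular}{|ll|}
    \hline
    Condition: & $P=(s_1,s_2)$ is open, $s_1$ and $s_2$ are proper, and\\
      & $\chi$ is an eventuality of $s_i$ such that $(P,i,\chi)$ has no piece.\\
    \hline
    Action: & Let $\delta$ be $D_{s_i,\chi}$ with each state letter $s$ replaced
      by $g_i(s)$.\\
      & Close $P$, and set $\sep_i(P):=\delta$ and
        $\sep_{\bar\imath}(P):=\neg\delta$.\\
    \hline
  \end{tabular}
\end{table}

Initially all pairs are open. We apply the rule in Table~\ref{tab:rule}, in any
order, for as long as possible. Each application closes a pair, so the process
stops. Let $I_i$ be the set of proper states of side~$i$ with the marker
$T_{\varphi_i}$. If all pairs in $I_1\times I_2$ are closed at the end, the result is
\[ \theta:=\bigvee_{s_1\in I_1}\ \bigwedge_{s_2\in I_2}\sep_1(s_1,s_2)\enspace. \]

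\begin{theorem}[Interpolation and Size]
  \label{thm:main}
  Let $L$ be any logic in Table~\ref{tab:logics}, and let $\varphi\to\psi$ be a valid
  implication of~$L$. Then the construction closes all pairs in $I_1\times I_2$, and
  $\theta$ is a Lyndon interpolant for $\varphi\to\psi$ in~$L$. Its size is
  elementary in the size of $\varphi\to\psi$.
\end{theorem}

\section{Consequences, Computation, and Limits}
\label{sec:cons}

In first-order syntax, UNTC is built from atoms and equalities using $\wedge$,
$\vee$, $\exists$, negation of formulae with at most one free variable, and
transitive closures $[\mathrm{TC}_{u,v}\,\xi](x,y)$ in which $\xi$ has no free
variables other than $u$ and~$v$~\cite{ff}.

\begin{corollary}
  Over any relational signature, every valid implication between UNTC formulae in
  one free variable, or between UNTC sentences, has a Lyndon interpolant of the
  same kind.
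\end{corollary}
\begin{proof}
  We translate each formula with free variables among $x,y$ into a program, by
  induction. Treat its outermost negations and transitive closures as atoms. Write
  it as a union of conjunctive queries, and remove equalities by identifying
  variables. Each query is an operation: its relational atoms are facts, and its
  other atoms fill slots. A variable on no slot is given a slot filled
  by~$\top?$. The converse translation just writes out the semantics. Neither
  translation introduces a symbol with a new polarity, so Theorem~\ref{thm:main}
  applies. For sentences, use $\exists x\,\theta$. \qed
\end{proof}

Beth's definability property follows in the usual way. Let $\varphi'$ be $\varphi$
with $p$ renamed to a fresh letter~$p'$, and suppose that
$\varphi\wedge\varphi'\to(p\leftrightarrow p')$ is valid. Then an interpolant
$\theta$ for $\varphi\wedge p\to(\varphi'\to p')$ contains neither $p$ nor~$p'$, and
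$\varphi\to(p\leftrightarrow\theta)$ is valid.

Our states are defined semantically, so the construction is not meant to be run as
it stands. However, over letters and atomic programs, satisfiability for UNTC, and
hence for all our logics, is decidable in elementary time~\cite{ff}. Testing all
formulae up to the size bound of Theorem~\ref{thm:main} therefore finds an
interpolant in elementary time. For a global logic $\mathrm{PDL}[\Ops]$ with pure
operations, the search needs only composition, $U$ and the operations in the input.

We do not claim that the size bound is optimal. Also, validity refers to all
structures throughout. Finite validity is a different notion as soon as loops are
present (see~\cite{bs}), and our proof does not address it.

\section{An Example}

Consider the following formulae of IPDL:
\begin{align*}
  \varphi&:=p\wedge[a^*]\big((p\to[a]\neg p)\wedge(\neg p\to[a]p)\big)
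            \wedge\dia{a^*\cap b}p\\
  \psi&:=\big(q\wedge[a^*](q\to[a;a]q)\big)\to\dia{b}q\enspace.
\end{align*}
Here $\Sigma_1=\{a,b\}$ and $\Sigma_2=\emptyset$. Take $(s_1,s_2)\in I_1\times I_2$
and the eventuality $\chi:=\dia{a^*\cap b}p$ of~$s_1$. Every candidate for
$(s_1,\chi)$ contains an $a$-path from the root to an element marked~$T_p$, and a
$b$-edge from the root to that element. Compatibility for side~1 forces $T_p$ and
$F_p$ to alternate along the path, so its length is even.

A compatible labelling for side~2 would have to put $T_q$ at all even positions of
the path. This conflicts with the marker $F_{\dia{b}q}$ at the root. So there is no
piece, and the rule closes the pair. The resulting separator implies
\[ \dia{(a;a)^*\cap b}\enspace, \]
and this simpler formula is already a Lyndon interpolant. Its subprogram $(a;a)^*$
occurs in neither input. It reflects the parity information carried by the states.

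Although $\psi$ is a PDL formula, there is no interpolant in CPDL. Indeed, take a
model of~$\varphi$ and unravel it into a tree in both directions, which preserves
CPDL formulae. Then let $q$ hold exactly at the $(a;a)^*$-successors of the root.
This makes $\psi$ false at the root.

\clearpage
\appendix

\section{Definability, Correctness, and Size}

We first establish the properties of states. We then prove
Proposition~\ref{prop:describe}, and finally Theorem~\ref{thm:main}.

\begin{lemma}
  \label{lem:basic}
  Let $G$ and $G'$ be graphs.
  \begin{enumerate}
  \item\label{basic:hom} If some map $G\to G'$ preserves the terminals and the facts
    whose symbols occur in~$\kappa_i$, then $G\preceq_iG'$.
  \item\label{basic:plug} Let $E(G)$ be the result of plugging $G$ into a fixed pair
    of elements of a graph~$E$. If $G\preceq_iG'$ then $E(G)\preceq_iE(G')$.
  \item\label{basic:safe} If $G$ and $G'$ are pointed, $G\preceq_iG'$, and $G'$ is
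    $i$-safe, then $G$ is $i$-safe.
  \end{enumerate}
\end{lemma}
\begin{proof}
  \ref{basic:hom}: The map extends to $G\parallel C\to G'\parallel C$, and it carries
  any image of a witness of~$\kappa_i$ along.
  \ref{basic:plug}: Given~$C$, let $C'$ be $E\parallel C$ with the fixed pair as its
  terminals. As structures, $E(G)\parallel C=G\parallel C'$, and likewise for~$G'$.
  \ref{basic:safe}: Take for $C$ a single element without facts. \qed
\end{proof}

\begin{lemma}
  \label{lem:index}
  The relation $\approx_i$ has finitely many classes, and their number is elementary
  in~$n$. Hence the same holds for the number of states.
\end{lemma}
\begin{proof}
  We give a communication protocol in which Alice, who knows~$G$, and Bob, who
  knows~$C$, decide whether $G\parallel C$ is $i$-safe. They first tell each other
  whether their terminals coincide. If either pair does, both players identify their
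  terminals. Let $Z$ be the set of terminals, $A\supseteq Z$ the set of elements
  coming from~$G$, and $B$ the set of all other elements. Only symbols of~$\kappa_i$
  matter, and Bob sends all his facts on~$Z$ with these symbols. Now Alice knows the
  facts inside~$A$. Every other fact lies inside $B\cup Z$ and is known to Bob.

  The players then treat the subprograms~$\rho$ of~$\kappa_i$ from the inside out,
  and achieve the following for the relation denoted by~$\rho$ in $G\parallel C$.
  \begin{quote}
    Alice knows $\rho\cap A^2$ and Bob knows $\rho\cap B^2$. Each of
    $\rho\cap(A\times B)$ and $\rho\cap(B\times A)$ is the union of a list of
    $r_\rho$ possibly empty rectangles, where $r_\rho\geq1$ depends only on~$\rho$.
    Alice knows the $A$-sides of these rectangles and Bob knows the $B$-sides.
  \end{quote}
  We regard atomic programs and flat tests as operations without slots, which leaves
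  three cases.

  \noindent\emph{Case~1 (union):} Concatenate the lists. No communication is needed.

  \noindent\emph{Case~2 ($\rho=O(\rho_1,\dots,\rho_m)$):} A \emph{shape} assigns to
  each element of~$O$ one of four places: the source, the target, $A\setminus Z$,
  or~$B$. For each slot with one end in~$A$ and the other in~$B$, it also selects a
  rectangle from the corresponding list. We discard shapes in which a fact of~$O$
  meets both $A\setminus Z$ and~$B$, since no homomorphism has such a shape. There are
  at most $r_\rho:=4^{|O|}\prod_jr_{\rho_j}$ shapes.

  Fix a shape. A map on~$O$ of that shape has an $A$-part and a $B$-part, and each
  condition in the definition of $O(\rho_1,\dots,\rho_m)$ concerns only one of them.
  Facts and slots inside~$A$ are checked by Alice. Slots inside~$B$ are checked by
  Bob, and so are facts meeting~$B$, because the shape tells him the positions
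  in~$Z$. For a crossing slot, each player checks one side of the selected rectangle.
  So the admissible maps of this shape form the product of a set known to Alice and
  a set known to Bob. For every shape, the players announce whether their sets are
  empty. This determines $\rho\cap A^2$ for Alice and $\rho\cap B^2$ for Bob. Each shape
  that puts the terminals of~$O$ on different sides contributes one rectangle.

  \noindent\emph{Case~3 ($\rho=\sigma^*$):} Let the two lists for~$\sigma$ be
  $(A_j\times B_j)_j$ and $(B'_k\times A'_k)_k$. For all $j$ and~$k$, Alice announces
  whether $(\sigma\cap A^2)^*$ leads from some element of~$A'_k$ to some element
  of~$A_j$. Bob does the same for $(\sigma\cap B^2)^*$ from $B_j$ to~$B'_k$. A step
  through a rectangle may start and end at any elements of its two sides. Hence both
  players now know which sequences of rectangles a $\sigma$-path can use in
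  succession. So Alice knows $\rho\cap A^2$, and Bob knows $\rho\cap B^2$.

  Now group the paths from $A$ to~$B$ by the first rectangle $A_j\times B_j$ which they
  use. Each group yields a rectangle. Its $A$-side consists of the elements which
  reach~$A_j$ inside~$A$, and is known to Alice. Its $B$-side consists of the elements
  of~$B$ reachable from~$B_j$, and is known to Bob. Paths from $B$ to~$A$ are symmetric,
  so we can take $r_\rho:=r_\sigma$.

  Finally, the players announce which of their relations and rectangle sides
  for~$\kappa_i$ are empty. The transcript then determines whether $G\parallel C$ is
  $i$-safe. We have $r_\rho\leq2^{O(|\rho|)}$, so the protocol uses
  $b=2^{O(|\kappa_i|)}$ bits, sent in a fixed order. Each of Alice's bits is a function
  of~$G$ and the earlier bits. Thus $G$ determines a function from strings of fewer
  than $b$ bits to bits. Two graphs with the same function produce the same transcript
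  against every~$C$, and so are related by~$\approx_i$. There are at most $2^{2^b}$ such
  functions. \qed
\end{proof}

\begin{lemma}
  \label{lem:real}
  Let $M$ be marked for side~$i$.
  \begin{enumerate}
  \item\label{real:safe} $\pad{M}$ is $i$-safe. In particular, every representative
    $R_s$ of side~$i$ is $i$-safe.
  \item\label{real:comp} Let $H$ be a finite structure without markers, and let
    $h\colon H\to\pad{M}$ preserve the facts with symbols in $\sig^-(\varphi_i)$. Let
    $\lambda(v)$ be the state of $(\pad{M},h(v))$. Then $\lambda$ is compatible with
    $(H,r)$ for every $r\in H$.
  \item\label{real:cand} Let $\chi$ be an eventuality of the state~$s$ of
    $(\pad{M},x)$. Then there are a candidate $(H,r,\lambda)$ for $(s,\chi)$ and a
    homomorphism $h\colon H\to M$ such that $h(r)=x$ and each $\lambda(v)$ is the state
    of $(\pad{M},h(v))$.
  \end{enumerate}
\end{lemma}
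\begin{proof}
  \ref{real:safe}: In~$M$ the formulae $\chi$ and $\dia{\chi^\flat}$ are equivalent for
  each basic~$\chi$, so $M$ is $i$-safe. This settles the global case. Otherwise, the
  source of any witness of~$\kappa_i$ carries a marker~$F_\chi$, so a homomorphism
  to~$\pad{M}$ sends it into~$M$. If $L$ is connected, then the witness is connected by
  its facts and $\infty$ is not adjacent to~$M$. If $L$ is forward, then all elements of
  the witness are reachable from its source and no edge leads from $M$ to~$\infty$. In
  both cases the whole image would lie in~$M$, which is impossible.

  \ref{real:comp}: In $H[\lambda]$, replace the copies of $R_{\lambda(v)}$ one at a time
  by copies of $(\pad{M},h(v))$. By Lemma~\ref{lem:basic}\ref{basic:plug}, this does not
  change the $\approx_i$-class. The result maps to $(\pad{M},h(r))$, by $h$ on~$H$ and by
  the identity on each copy. Now use Lemma~\ref{lem:basic}\ref{basic:hom} and
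  $(\pad{M},h(r))\approx_iR_{\lambda(r)}$.

  \ref{real:cand}: Since $\chi$ holds at~$x$, some witness of~$\chi^\flat$ has a
  homomorphism $h$ to~$M$ which sends its source~$r$ to~$x$. Delete the markers from the
  witness to obtain~$H$, and apply~\ref{real:comp}. The deleted markers are restored by
  the labels, because $h$ preserves them. \qed
\end{proof}

An equivalence relation on finite graphs is a \emph{congruence} for a set of operations
if, for each operation~$O$ in the set, the class of $O(G_1,\dots,G_m)$ depends only on
the classes of the~$G_j$.

\begin{lemma}
  \label{lem:split}
  Let $\rho$ be flat, and let $\sim$ be a congruence with $N$ classes for composition and
  the operations in~$\rho$. For each class~$c$ that meets $\wit(\rho)$, there is a flat
  program~$\rho_c$ with $\wit(\rho_c)=\wit(\rho)\cap c$. It uses only these operations and
  the symbols of~$\rho$, and its size is elementary in $N+|\rho|$.
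\end{lemma}
\begin{proof}
  We use induction on~$\rho$, omitting from unions all terms that are undefined. Atomic
  programs and tests have one witness, so $\rho_c:=\rho$. For a union take
  $\rho_c\cup\rho'_c$. For $O(\rho_1,\dots,\rho_m)$ take the union of the programs
  $O((\rho_1)_{c_1},\dots,(\rho_m)_{c_m})$ over all tuples of classes which $O$ sends
  to~$c$.

  For $\sigma^*$, note that the classes form a finite monoid under composition, whose unit
  is the class of the witness of~$\top?$. Consider the words over the classes meeting
  $\wit(\sigma)$ whose product is~$c$. They form a non-empty language recognised by an
  automaton with $N$ states. By Kleene's theorem, this language has a regular expression
  of size $2^{O(N)}$ without the empty set. Replace each letter~$d$ in it by~$\sigma_d$, and
  the empty word by~$\top?$.

  Each step multiplies the maximal size by at most $2^{O(N)}\cdot N^{|\rho|}\cdot|\rho|$, and
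  the depth of the induction is at most~$|\rho|$. \qed
\end{proof}

\begin{lemma}
  \label{lem:erase}
  Let $\rho$ be a flat program without markers, built with $U$ and the operations of~$L$.
  There is a negation-free formula~$D$ of~$L$, using only symbols of~$\rho$ and of size
  elementary in~$|\rho|$, such that for all $M$ and all $x\in M$, the formula $D$ holds
  at~$x$ in~$M$ iff $\dia{\rho}$ holds at~$x$ in~$\pad{M}$.
\end{lemma}
\begin{proof}
  If $L$ is global then $D:=\dia{\rho}$ will do. In the other two cases we use the fact
  that a formula without $\neg$, $\bot$ and markers holds at~$\infty$, and that such a
  program contains $(\infty,\infty)$.

  \noindent\emph{Case~1 ($L$ is connected):} We assign to~$\rho$ a finite non-empty set of
  \emph{summands} whose union is~$\rho$ in every~$\pad{M}$. A summand is a program of~$L$,
  or a rectangle $\alpha\times\beta$ given by two formulae of~$L$. Summands contain neither
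  $\neg$ nor~$\bot$. Atomic programs and tests are their own summands, $U$ has the summand
  $\top\times\top$, and a union collects the summands of both arguments.

  Operations distribute over unions. So for $O(\rho_1,\dots,\rho_m)$ it suffices to turn
  each choice of one summand per slot into one summand. Delete the slots which received a
  rectangle, and impose its two formulae as tests on the ends of the slot. The remaining
  slots split~$O$ into connected components. A component without a terminal can be mapped
  to~$\infty$, so we drop it. If the two terminals lie in one component, then that
  component defines a program. Otherwise their two components define formulae $\alpha$
  and~$\beta$, and we obtain $\alpha\times\beta$.

  These programs and formulae are expressible in~$L$. A test can be composed with the
  program in an incident slot, and a component without slots is just a conjunction of
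  tests. In CPDL$^+$ and CPDL$^+_k$ each component is itself an operation of~$L$; here a
  component with only one terminal uses it as both source and target. For composition we
  only need formulae of the forms $\dia{C}\alpha$ and $\dia{C^-}\beta$. Converse,
  intersection and $\lp$ have no elements besides their terminals, and need only tests and
  the remaining arguments.

  For $\sigma^*$, let $C$ be the union of the program summands of~$\sigma$, or $\top?$ if
  there are none. Let $\alpha_j\times\beta_j$ be its rectangles. The summands of $\sigma^*$
  are $C^*$ and, if there is at least one rectangle,
  \[ \Big(\dia{C^*}\bigvee\nolimits_j\alpha_j\Big)\times
     \Big(\dia{(C^*)^-}\bigvee\nolimits_j\beta_j\Big)\enspace. \]
  A path which uses a rectangle is covered by looking at its first and last such steps.
  Conversely, $\sigma$ leads from each $\alpha_j$ to~$\infty$ and from $\infty$ to
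  each~$\beta_k$.

  Let $D$ be the disjunction of $\dia{C}$ over the program summands~$C$ of~$\rho$, and
  of~$\alpha$ over its rectangles $\alpha\times\beta$. Every such $\beta$ holds at~$\infty$,
  so $D$ is equivalent to $\dia{\rho}$ in~$\pad{M}$. As $L$ is connected, $D$ has the same
  value at $x\in M$ in $M$ and in~$\pad{M}$.

  \noindent\emph{Case~2 ($L$ is forward):} Write $x\rho y$ if $(x,y)$ belongs to~$\rho$
  in~$\pad{M}$. We first observe:
  \begin{equation}
    \label{eq:source}
    \text{if } z\rho y \text{ and } z\neq y \text{, then } \infty\rho y\enspace.
  \end{equation}
  This is clear for atomic programs and~$U$, vacuous for tests and loops, and inherited by
  unions and intersections. If $z\rho w\rho'y$, then either $w\neq y$ and
  $\infty\rho\infty\rho'y$, or $w=y$ and $\infty\rho y\rho'y$. For a star, consider the first
  step that enters~$y$.

  We now define negation-free formulae $A$ and~$B$, a negation-free program~$C$, and a finite
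  set~$\Rect$ of pairs of negation-free formulae. They are evaluated in~$M$, and satisfy the
  following for all $x,y\in M$:
  \begin{itemize}
  \item $x\rho\infty$ iff $A$ holds at~$x$, and $\infty\rho y$ iff $B$ holds at~$y$;
  \item $x\rho y$ iff $(x,y)\in C$ or $(x,y)\in\alpha\times\beta$ for some
    $(\alpha,\beta)\in\Rect$;
  \item if $(\alpha,\beta)\in\Rect$, then $\alpha$ implies~$A$ and $\beta$ implies~$B$.
  \end{itemize}
  In particular, $\ell:=\dia{\lp(C)}\vee\bigvee_{(\alpha,\beta)\in\Rect}(\alpha\wedge\beta)$
  holds at~$x$ iff $x\rho x$. In the table below, unprimed data belong to~$\sigma$ and primed
  data to~$\sigma'$. The pairs $(\alpha,\beta)$ and $(\alpha',\beta')$ range over $\Rect$
  and~$\Rect'$.
  \[
    \begin{array}{c|c|c|c|c}
      \rho & A & B & C & \Rect\\ \hline
      a & \bot & \top & a & \emptyset\\
      \text{a test} & \bot & \bot & \rho & \emptyset\\
      U & \top & \top & \bot? & (\top,\top)\\
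      \sigma\cup\sigma' & A\vee A' & B\vee B' & C\cup C' & \Rect\cup\Rect'\\
      \lp(\sigma) & \bot & \bot & \ell? & \emptyset\\
      \sigma\cap\sigma' & A\wedge A' & B\wedge B' & C_\cap &
        (\alpha\wedge\alpha',\beta\wedge\beta')\\
      \sigma;\sigma' & A\vee\dia{C}A' & B'\vee(B\wedge\ell') & C;C' &
        (A,B'),\ (\dia{C}\alpha',\beta'),\ (\alpha,\beta\wedge\ell')\\
      \sigma^* & \dia{C^*}A & B & C^* & (\dia{C^*}A,B)
    \end{array}
  \]
  Here $C_\cap$ is the union of $C\cap C'$, all $\alpha?;C';\beta?$, and all
  $\alpha'?;C;\beta'?$. The third property can be read off the table, and so can the ``if''
  directions of the first two. The ``only if'' directions need an argument just in the last
  two rows.

  \emph{Composition.} Let $x,y\in M$. If $x\sigma w\sigma'\infty$, then either the first step
  is a $C$-step and $A'$ holds at~$w$, or $A$ holds at~$x$. If $\infty\sigma w\sigma'y$, then
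  either $w\neq y$ and $B'$ holds at~$y$ by~\eqref{eq:source}, or $w=y$ and $B\wedge\ell'$ holds
  there. Finally, let $x\sigma w\sigma'y$. If $w=\infty$, then $(x,y)\in A\times B'$. If the first
  step is a $C$-step, then $(x,y)$ lies in $C;C'$ or in some $\dia{C}\alpha'\times\beta'$.
  Otherwise the first step lies in some $\alpha\times\beta$. Then $w=y$ gives
  $(x,y)\in\alpha\times(\beta\wedge\ell')$, and $w\neq y$ gives $(x,y)\in A\times B'$
  by~\eqref{eq:source}.

  \emph{Star.} Take a shortest $\sigma$-path between the two elements in question. Suppose it
  starts in~$M$ and does not consist of $C$-steps only. Its first other step starts at an
  element satisfying~$A$, so $\dia{C^*}A$ holds at its start. If the path is non-empty and ends
  at $y\in M$, then its last step comes from an element other than~$y$, so $B$ holds at~$y$
  by~\eqref{eq:source}. These two observations prove all three equivalences.

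  We put $D:=\dia{C}\vee A$, using the data for~$\rho$. This is correct by the three properties.
  It belongs to~$L$ if $L$ is loop-PDL, and also if $L$ is IPDL, where $\lp(C)=C\cap\top?$. If
  $L$ is PDL, then the rows for $\lp$ and $\cap$ are not used. In the other rows, $A$ and~$C$ do
  not depend on $B$, $\Rect$ or~$\ell$, so $D$ belongs to PDL.

  In both cases, one step of the induction raises the total size of the data at most to a power
  $O(|\rho|)$. There are at most $|\rho|$ steps, so the size of~$D$ is elementary. \qed
\end{proof}

\begin{proof}[of Proposition~\ref{prop:describe}]
  Let $S$ be the union of the tests $s'?$ over all proper states~$s'$ of side~$i$. In
  $\chi^\flat$, working from the inside out, replace every subprogram~$\sigma$ (including
  $\chi^\flat$ itself) by $S;\sigma;S$. Put the test $s?$ in front, and call the result~$\rho_0$.
  Every element of a witness of~$\chi^\flat$ is a terminal of the witness used for some
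  subprogram, since non-terminal elements of operations lie on slots. Hence each witness
  of~$\rho_0$ is a witness of~$\chi^\flat$ with at least one state letter on every element, and
  with $s$ on the source. Conversely, if we put exactly one state letter on each element of a
  witness of~$\chi^\flat$, with $s$ on the source, then we obtain a witness of~$\rho_0$.

  For a finite graph~$W$, form $\widetilde{W}$ by gluing a copy of $R_{s'}$ at~$v$ whenever $v$
  carries the state letter~$s'$. Put $W\sim W'$ iff $\widetilde{W}\approx_i\widetilde{W'}$. Let $O$
  be an operation of~$\rho_0$, and let $W=O(W_1,\dots,W_m)$. The graphs $\widetilde{W}$ and
  $O(\widetilde{W}_1,\dots,\widetilde{W}_m)$ differ only in that the second may have several copies
  of one representative at one element. So each maps homomorphically to the other. By
  Lemmas~\ref{lem:basic} and~\ref{lem:index}, $\sim$ is a congruence for these operations with an
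  elementary number of classes.

  Call $W$ \emph{good} if $\widetilde{W}$, pointed at its source, is $\preceq_iR_s$. Forgetting the
  target is a special case of plugging. So by Lemma~\ref{lem:basic}\ref{basic:plug}, goodness
  depends only on the $\sim$-class. We relate good witnesses to candidates in two steps.

  \noindent\emph{From candidates to good witnesses.} Let $(H,r,\lambda)$ be a candidate. Some
  witness of~$\chi^\flat$ has a homomorphism~$f$ to~$H$, with the markers given by~$\lambda$, which
  sends its source to~$r$. Put the letter $\lambda(f(v))$ on each element~$v$. This gives a
  witness~$W$ of~$\rho_0$. The map $f$ extends to a map $\widetilde{W}\to H[\lambda]$ which preserves
  all facts except state letters. Since $\lambda$ is compatible, $W$ is good.

  \noindent\emph{From good witnesses to candidates.} Let $W$ be a good witness of~$\rho_0$ with
  source~$r$. For each~$v$, let $\lambda(v)$ be one of its state letters, choosing $\lambda(r)=s$.
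  Let $H$ be $W$ without its markers and state letters. Then $H[\lambda]$ maps
  into~$\widetilde{W}$, so $\lambda$ is compatible with $(H,r)$. Also, $\widetilde{W}$ is $i$-safe by
  Lemma~\ref{lem:basic}\ref{basic:safe} and Lemma~\ref{lem:real}\ref{real:safe}. Thus, if $v$ carries
  $T_\xi$ in~$W$, then $F_\xi$ is not a marker of $\lambda(v)$. As $\lambda(v)$ is proper, $T_\xi$ is
  one of its markers. So the labels restore all markers of~$W$, and $(H,r,\lambda)$ is a candidate.

  A candidate exists by Lemma~\ref{lem:real}\ref{real:cand}, and hence so does a good witness. By
  Lemma~\ref{lem:split}, the union $\rho_1$ of the programs $(\rho_0)_c$, over the good classes~$c$
  meeting $\wit(\rho_0)$, has exactly the good witnesses of~$\rho_0$ as its witnesses. We now erase
  from~$\rho_1$ all symbols other than state letters and the members of~$\Sigma_i$. Tests on such
  letters become $\top?$, such atomic programs become~$U$, and such facts are deleted from
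  operations. The last step is needed only for UNTC, which has all operations. The witnesses of the
  resulting program~$\rho_2$ are those of~$\rho_1$ with the erased facts deleted.

  Let $D_{s,\chi}$ be the formula which Lemma~\ref{lem:erase} provides for~$\rho_2$. It holds at~$x$
  in~$M$ iff some good witness of~$\rho_0$ has a map to~$\pad{M}$ which sends its source to~$x$ and
  preserves state letters and $\Sigma_i$-facts. By the two steps above, this is equivalent to the
  condition in the proposition. In one direction we compose with~$f$, and in the other we keep the
  same map. The size of $D_{s,\chi}$ is elementary by Lemmas~\ref{lem:index}, \ref{lem:split}
  and~\ref{lem:erase}. \qed
\end{proof}

\begin{lemma}
  \label{lem:sep}
  Let $P=(s_1,s_2)$ be closed and $i\in\{1,2\}$. Then $\sep_i(P)$ is $i$-admissible, holds at all
  points in~$s_i$, and fails at all points in~$s_{\bar\imath}$.
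\end{lemma}
\begin{proof}
  We use induction on the order in which pairs are closed. Let the rule close~$P$ because of the
  eventuality~$\chi$ of~$s_i$, and let $\delta$ be the formula it constructs. It suffices to prove the
  claim for $\sep_i(P)=\delta$, since the claim for $\neg\delta$ follows. Below, ``open'' and the guards
  refer to the moment before $P$ is closed. The induction hypothesis gives three facts about each
  proper state~$s$ of side~$i$:
  \begin{enumerate}
  \item\label{g:adm} $g_i(s)$ is $i$-admissible;
  \item\label{g:true} $g_i(s)$ holds at all points in~$s$;
  \item\label{g:open} if $g_i(s)$ holds at a proper point of side~$\bar\imath$, then $s$ and the state
    of that point form an open pair.
  \end{enumerate}
  Since $D_{s_i,\chi}$ is negation-free, \ref{g:adm} shows that $\delta$ is $i$-admissible. To evaluate
  $\delta$ in a structure~$M$, we interpret each state letter~$s$ as the set defined by $g_i(s)$ and apply
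  Proposition~\ref{prop:describe}.

  Let $(\pad{M},x)\in s_i$. Take the candidate and the homomorphism~$h$ from
  Lemma~\ref{lem:real}\ref{real:cand}. By~\ref{g:true}, each $h(v)$ satisfies the guard of its label. So
  $\delta$ holds at~$x$.

  Let $(\pad{M},y)\in s_{\bar\imath}$, and suppose that $\delta$ holds at~$y$. We obtain a candidate
  $(H,r,\lambda_i)$ for $(s_i,\chi)$ and a map $h\colon H\to\pad{M}$ with $h(r)=y$. This map preserves
  $\Sigma_i$-facts, and $g_i(\lambda_i(v))$ holds at $h(v)$ whenever $h(v)\in M$. Let
  $\lambda_{\bar\imath}(v)$ be the state of $(\pad{M},h(v))$ on side~$\bar\imath$. All facts of~$H$ have
  symbols in $\sig^+(\varphi_i)$, so those with symbols in $\sig^-(\varphi_{\bar\imath})$ are
  $\Sigma_i$-facts. By Lemma~\ref{lem:real}\ref{real:comp}, $\lambda_{\bar\imath}$ is compatible with
  $(H,r)$.

  If $h(v)\in M$, then $(\lambda_1(v),\lambda_2(v))$ is open by~\ref{g:open}. If $h(v)=\infty$, then this
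  pair has an improper component, and such pairs are never closed. So we have found a piece for
  $(P,i,\chi)$, contradicting the condition of the rule. \qed
\end{proof}

\begin{lemma}
  \label{lem:model}
  If some pair in $I_1\times I_2$ is open at the end of the construction, then
  $\varphi_1\wedge\varphi_2$ is satisfiable.
\end{lemma}
\begin{proof}
  We first check that $(P,i,\chi)$ has a piece whenever $P=(s_1,s_2)$ is open and $\chi$ is an eventuality
  of~$s_i$. If $s_{\bar\imath}$ is proper, this holds because the rule is not applicable. Otherwise let
  $R_{s_{\bar\imath}}=(\pad{M},\infty)$ and take any candidate for $(s_i,\chi)$. The constant map
  to~$\infty$ preserves its facts. So the constant labelling by~$s_{\bar\imath}$ is compatible by
  Lemma~\ref{lem:real}\ref{real:comp}. All the resulting pairs have an improper component and are therefore
  open.

  We build finite structures $N_0,N_1,\dots$ whose elements~$x$ are labelled by open pairs
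  $(\lambda_1(x),\lambda_2(x))$. Each element carries the markers of both its states. The structure~$N_0$ has
  one element~$x_0$, labelled by the given pair. To obtain $N_{m+1}$, consider every element~$x$ that is new
  in~$N_m$, every side~$i$, and every eventuality~$\chi$ of $\lambda_i(x)$. Take a piece for these data and
  glue a copy of it, by its root, at~$x$. The new elements keep their labels from the piece. Let $N$ be the
  union of all the~$N_m$, and fix a side~$i$.

  \noindent\emph{Claim~1: $N$ is $i$-safe.} Witnesses are finite, so it suffices to treat each~$N_m$. For
  $x\in N_m$, let $S_x$ be the graph, pointed at~$x$, which consists of~$x$, the pieces glued at~$x$ in~$N_m$,
  the pieces glued at their non-root elements, and so on, with the markers of side~$i$. We show
  $S_x\preceq_iR_{\lambda_i(x)}$, starting with the newest elements.

  The graph $S_x$ is obtained by gluing finitely many pointed graphs together at~$x$. One of them is $x$ alone
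  with its markers, which maps into $R_{\lambda_i(x)}$. Each of the others is a piece $(H,r)$ with $S_v$ glued
  at every $v\neq r$. By the induction hypothesis and Lemma~\ref{lem:basic}, such a graph is
  $\preceq_i(H[\lambda_i],r)$. Both labellings of a piece are compatible, so it is
  $\preceq_iR_{\lambda_i(x)}$, whichever side the piece was chosen for. By
  Lemma~\ref{lem:basic}\ref{basic:plug}, $S_x$ is therefore $\preceq_i$ a graph made of several copies of
  $R_{\lambda_i(x)}$ glued at their distinguished elements. This graph folds onto a single copy, which
  completes the induction. In particular $S_{x_0}\preceq_iR_{\lambda_i(x_0)}$. So $N_m$ is $i$-safe by
  Lemma~\ref{lem:basic}\ref{basic:safe} and Lemma~\ref{lem:real}\ref{real:safe}.

  \noindent\emph{Claim~2: Let $\lambda_i(x)$ be proper and let $\chi$ be a subformula of~$\varphi_i$. If $\chi$
  is positive and $x$ carries~$T_\chi$, then $\chi$ holds at~$x$ in~$N$. If $\chi$ is negative and $x$
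  carries~$F_\chi$, then $\chi$ fails at~$x$ in~$N$.} We use induction on~$\chi$. The Boolean cases are
  immediate, because the markers of a proper state record the truth values at an element of some structure. So
  let $\chi$ be basic.

  Suppose that $\chi$ is positive and $x$ carries~$T_\chi$. Then a piece for~$\chi$ was glued at~$x$. All its
  labels on side~$i$ are proper, and $\dia{\chi^\flat}$ holds at~$x$ inside it. If $\chi$ is a letter, we are
  done. Otherwise each outermost test~$\xi$ of~$\chi$ is positive. By the induction hypothesis, $\xi$ holds
  in~$N$ at all elements of the piece which carry~$T_\xi$. Programs are monotone in their outermost tests, so
  $\chi$ holds at~$x$.

  Suppose that $\chi$ is negative, $x$ carries~$F_\chi$, and $\chi$ nevertheless holds at~$x$. Each outermost
  test~$\xi$ of~$\chi$ is negative. We claim that every element~$v$ at which $\xi$ holds carries~$T_\xi$. If
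  $\lambda_i(v)$ is improper, this is true by the definition of padding. If it is proper, then $v$ does not
  carry~$F_\xi$ by the induction hypothesis, so it carries~$T_\xi$. By monotonicity, $\dia{\chi^\flat}$ holds
  at~$x$. Hence $F_\chi?;\chi^\flat$ is non-empty in~$N$, contradicting Claim~1.

  The element~$x_0$ has proper labels and carries $T_{\varphi_1}$ and~$T_{\varphi_2}$. By Claim~2 for both sides,
  $\varphi_1\wedge\varphi_2$ holds at~$x_0$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
  As $\varphi\to\psi$ is valid, $\varphi_1\wedge\varphi_2$ is unsatisfiable. By Lemma~\ref{lem:model}, all pairs in
  $I_1\times I_2$ are closed, so $\theta$ is defined. It is $1$-admissible by Lemma~\ref{lem:sep}.

  If $\varphi$ holds at~$x$ in~$M$, then the state~$s_1$ of $(\pad{M},x)$ on side~1 lies in~$I_1$. By
  Lemma~\ref{lem:sep}, all conjuncts of the disjunct for~$s_1$ hold at~$x$, so $\theta$ holds there. If $\psi$ fails
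  at~$x$, then the state~$s_2$ of $(\pad{M},x)$ on side~2 lies in~$I_2$. By the same lemma, the conjunct for~$s_2$
  fails in every disjunct, so $\theta$ fails at~$x$. Thus $\theta$ is a Lyndon interpolant.

  Let $K$ be the number of pairs, and let $E$ bound the sizes of the formulae $D_{s,\chi}$. Both are elementary
  in~$n$, by Lemma~\ref{lem:index} and Proposition~\ref{prop:describe}. If all separators so far have size at
  most~$z$, then the guards have size $O(Kz)$ and the next separators have size $O(EKz)$. The rule is applied at most
  $K$ times, so the size of~$\theta$ is at most $(2EK)^{O(K)}$, which is elementary in~$n$. \qed
\end{proof}

\end{document}
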